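\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{te}{Theorem}
\newtheorem{lem}[te]{Lemma}
\newtheorem{pr}[te]{Proposition}
\newtheorem{con}[te]{Conjecture}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\Ac{{\mathcal A}}\def\Ec{{\mathcal E}}\def\Kc{{\mathcal K}}
\def\Lc{{\mathcal L}}\def\Mc{{\mathcal M}}\def\Nc{{\mathcal N}}\def\Pc{{\mathcal P}}
\def\ab{{\mathbf a}}
\def\Dec{\operatorname{Dec}}
\def\diam{\operatorname{diam}}

\begin{document}

\title[Decouplings with optimal logarithmic loss]{Decouplings with optimal logarithmic loss for smooth surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the decoupling conjecture of Bourgain, Demeter and Kemp for all smooth surfaces in $\R^3$, with the loss $\delta^{-\epsilon}$ replaced by $(\log\frac1\delta)^{1/4}$. This is optimal, already among real analytic surfaces of revolution. There is no loss when $p<4$, or when the Gaussian curvature vanishes identically.
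\end{abstract}
\maketitle

\section{Background and the main result}

Let $\Omega\subset\R^2$ be a finite union of closed triangles, and let $S$ be the graph over $\Omega$ of a smooth function $g:\R^2\to\R$. For $E\subset\R^2$ write
$$\Nc_\delta(g,E)=\{(\xi',\xi_3):\;\xi'\in E,\;|\xi_3-g(\xi')|\le\delta\},\qquad \Nc_\delta(S)=\Nc_\delta(g,\Omega).$$
We define $f_\tau$ by $\widehat{f_\tau}=\widehat f\,1_\tau$. As in \cite{BDK}, a set $\tau$ is an \emph{essentially flat box} if $R\subset\tau\subset1000R$ for some rectangular box $R$.

The starting point is the following theorem of Bourgain and Demeter \cite{BD1}, \cite{BD2}.

\begin{te}
Suppose that the Gaussian curvature of $S$ never vanishes, and let $\Pc_\delta(S)$ consist of the parts of $\Nc_\delta(S)$ above the squares of a $\delta^{1/2}$-grid. If $2\le p\le4$ and $\widehat f$ is supported in $\Nc_\delta(S)$, then
\begin{equation}\label{eps}
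\|f\|_p\lesssim_\epsilon\delta^{-\epsilon}|\Pc_\delta(S)|^{\frac12-\frac1p}\Big(\sum_{\tau\in\Pc_\delta(S)}\|f_\tau\|_p^p\Big)^{1/p}.
\end{equation}
\end{te}

Bourgain, Demeter and Kemp \cite{BDK} proposed to drop the curvature hypothesis.

\begin{con}\label{conj}
If $g$ is real analytic, then \eqref{eps} holds with $p=4$ for some partition $\Pc_\delta(S)$ of $\Nc_\delta(S)$ into essentially flat boxes.
\end{con}

Their main theorem confirms this for the surfaces of revolution $g(\xi')=\gamma(|\xi'|)$, $\frac12\le|\xi'|\le2$. After further work of Kemp \cite{K}, Li and Yang \cite{LY} proved \eqref{eps} for all smooth surfaces. They use either flat rectangles with overlap $O(\delta^{-\epsilon})$, or disjoint subsets of such rectangles. Guth, Maldague and Oh \cite{GMO} found an $l^2$ version with overlapping boxes. All these results lose $\delta^{-\epsilon}$.

Better bounds are known under positive curvature. Guth, Maldague and Wang \cite{GMW} obtained a power of $\log\frac1\delta$ for the parabola. Wan and Yang \cite{WY} removed the loss below the critical exponent for positively curved hypersurfaces. For the elliptic paraboloid in $\R^3$, Lai and Xu \cite{LX} showed that the $l^2$ decoupling constant in $L^4$ has order $(\log\frac1\delta)^{1/4}$. See also \cite{El}, and the earlier discrete estimate of Herr and Kwak \cite{HK}.

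We determine the optimal loss in Conjecture \ref{conj}. The curvature may change sign and vanish to any order, and analyticity is not needed.

\begin{te}[Main result]\label{main}
Let $g$ be smooth, let $k$ be the maximal rank of $D^2g$ on $\Omega$, and let $2<p\le4$. Put
$$\Lc(\delta)=\log\tfrac2\delta\quad\text{if }p=4\text{ and }k=2,\qquad\Lc(\delta)=1\quad\text{otherwise}.$$
For each $0<\delta<1$ there is a partition $\Pc_\delta(S)$ of $\Nc_\delta(S)$ into $\sim\delta^{-k/2}$ essentially flat boxes such that
\begin{equation}\label{maineq}
\|f\|_p\lesssim_{g,\Omega,p}\Lc(\delta)^{\frac1p}\,|\Pc_\delta(S)|^{\frac12-\frac1p}\Big(\sum_{\tau\in\Pc_\delta(S)}\|f_\tau\|_p^p\Big)^{1/p}
\end{equation}
whenever $\widehat f$ is supported in $\Nc_\delta(S)$.
\end{te}

For the surfaces of revolution in \cite{BDK}, one takes for $\Omega$ a polygonal annulus slightly larger than the round one. One of these surfaces is the paraboloid, for which the factor $(\log\frac1\delta)^{1/4}$ is necessary; see Section \ref{s7}.

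The boxes will be the sets $\Nc_\delta(g,\omega)$, where $\omega$ runs over a partition of $\Omega$, up to null sets, into convex polygons with
$$\mu_g(\omega):=\sup\{|D^2g(\xi')(v,v)|:\;\xi'\in\omega,\;v\in\omega-\omega\}\le\delta.$$
Such a set lies between two convex prisms of thickness $\delta$ and $3\delta$, so it is an essentially flat box by John's theorem. Every partition of this kind has $\gtrsim\delta^{-k/2}$ elements. For $k=2$ this follows from the bound $|\det D^2g|^{1/2}|\omega|\lesssim\mu_g(\omega)$ on $\omega$. For $k=1$ it suffices to look at a segment along which $g$ has nonzero second derivative. Thus our partition has the least possible cardinality, up to constants, and only the upper bound on $|\Pc_\delta(S)|$ needs proof.

No earlier decoupling theorem is used. The one deep input is the trilinear restriction theorem of Bennett, Carbery and Tao \cite{BCT}, in the form due to Tao \cite{T}.

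\section{A case analysis based on the rank of the Hessian}

For a finite family of sets $B_j\subset\R^3$, let $\Dec_p(B_j)$ be the least $D$ such that $\|\sum f_j\|_p^p\le D\sum\|f_j\|_p^p$ whenever $\widehat{f_j}$ is supported in $B_j$. This constant is affine invariant. We record a standard fact.

\begin{lem}\label{box}
Let $B_1,\dots,B_n$ be parallelepipeds whose doubles have bounded overlap. Then $\Dec_p(B_j)\lesssim n^{p-2}$ for $p\ge2$. If moreover no point lies in more than $m$ of the sets $2B_i+2B_j$, then $\Dec_p(B_j)\lesssim(mn)^{\frac p2-1}$ for $2\le p\le4$.
\end{lem}
\begin{proof}
Choose $k_j$ with $\|k_j\|_1\lesssim1$, such that $\widehat{k_j}$ equals $1$ on $B_j$ and is supported in $2B_j$. The operator $(f_j)\mapsto\sum f_j*k_j$ maps $l^p(L^p)$ to $L^p$ with norm $O(1)$ for $p=2$ and $O(n)$ for $p=\infty$. For $p=4$ its norm is $O((mn)^{1/4})$, by Plancherel's theorem applied to the square. Now interpolate.
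\end{proof}

We call the first bound \emph{flat decoupling}. Later interpolations between decoupling inequalities use the same device of inserting the kernels $k_j$.

Theorem \ref{main} is trivial for $k=0$. Fix $k\in\{1,2\}$ and $p$, and put $d=k(p-2)/4$. In this section we reduce matters to the case of constant rank.

\begin{pr}\label{rank}
There is an absolute integer $N_0$ with the following property. Let $K\subset[-2,2]^2$ be a convex polygon, and let $\phi$ be smooth with $\|\phi\|_{C^{N_0}([-3,3]^2)}\le A_0$. Assume that we are in one of the following cases.

\textbf{Case 1.} $k=1$, and $\det D^2\phi=0$, $|D^2\phi|\ge1/A_0$ on $K$.

\textbf{Case 2.} $k=2$, and $|\det D^2\phi|\ge1/A_0$ on $K$.

\noindent Then for $0<\delta<1$ there is a partition of $K$ into $O(\delta^{-k/2})$ convex polygons $\omega$ with $\mu_\phi(\omega)\le\delta$ and $\Dec_p(\Nc_\delta(\phi,\omega))\lesssim\delta^{-d}\Lc(\delta)$. The constants depend only on $A_0$ and $p$.
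\end{pr}

As in \cite{LY}, the reduction uses polynomial approximation and rescaling. The new point is that the degenerate set can be decoupled with a gain, so that the iteration loses nothing.

Fix an integer $N>\max(N_0,\frac{100}{p-2})$. Let $\Kc$ be the compact set of polynomials $P$ of degree $<N$, without affine part, such that $\|D^2P\|\le1$ on the unit disc. If $k=1$ we also require $\det D^2P\equiv0$.

\begin{lem}\label{poly}
For each $P\in\Kc$ there are finitely many convex polygons $R_j\subset[-2,2]^2$ with disjoint interiors, and numbers $0<\lambda_j\le\frac12$, such that:

(a) $\bigcup R_j$ is a relative neighborhood of $\{\operatorname{rank}D^2P<k\}$ in $[-2,2]^2$;

(b) $\mu_P(R_j)\le\lambda_j/2$, $(\diam R_j)^N\le\lambda_j$ and $\sum\lambda_j^{k/2}\le\frac12$;

(c) $\|\sum f_j\|_p^p\le\frac12\sum\lambda_j^{-d}\|f_j\|_p^p$ whenever $\widehat{f_j}$ is supported in $\Nc_{\lambda_j}(P,R_j)$.
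\end{lem}
\begin{proof}
Let $r$ be small. Constants may depend on $P$ but not on $r$. We first cover a neighborhood of the set in (a) by two kinds of convex polygons. There will be $O(1)$ \emph{coarse} ones, with $\mu_P\lesssim r^{1/2}$. If $k=2$ there will also be $O(1/r)$ \emph{fine} ones, with $\mu_P\lesssim r^2$, for which the sets $\Nc_r(P,\cdot)$ have $\Dec_p\lesssim r^{-\frac78(p-2)}$.

Suppose that $\det D^2P\not\equiv0$. Its zero set in the square consists of finitely many points and arcs. Each point goes into a coarse square of side $r$. After possibly exchanging the coordinates, each arc is the graph of an analytic semialgebraic function $Y$ with $|Y'|\le1$. Put $Z(x)=P(x,Y(x))$. The domain of $Y$ splits into $O(1)$ intervals, on each of which either $|Y''|\ge r^{1/2}$, or $|Z''|\ge r^{1/2}$, or both are at most $r^{1/2}$.

In the last case the closed subarc lies in the interior of a parallelogram of width $O(r^{1/2})$ on which $P$ is within $O(r^{1/2})$ of an affine function. This parallelogram is coarse, since all norms on polynomials of degree $<N$ are equivalent.

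In the first two cases we take the closed squares of an $r$-grid that meet the closed subarc. The corresponding sets lie in cubes of side $O(r)$ along the curve $(x,Y,Z)$. If, say, $|Y''|\ge r^{1/2}$, then $\{x:|Y(x)+Y(c-x)-c'|\lesssim r\}$ consists of at most two intervals of length $O(r^{1/4})$. So Lemma \ref{box} applies with $n\lesssim r^{-1}$ and $m\lesssim r^{-3/4}$, and these squares are fine.

If $\det D^2P\equiv0$, it is classical that $P$ depends only on $x$, after a rotation (see \cite{LY}). The set $\{|P''|\le r^{1/2}\}$ consists of $O(1)$ coarse strips, which suffices if $k=1$. If $k=2$ we cut the remainder into strips of width at most $r$. They are fine, by the same count in the $(\xi_1,\xi_3)$ plane.

Now cut all polygons along the sides of $[-2,2]^2$ and along the lines containing the sides of the coarse ones. Discard repeated and already covered pieces, so that the interiors become disjoint. Then cut along a grid of side $r^{2/N}/2$. Each polygon yields $O(r^{-4/N})$ pieces $R_j$. Let $\lambda_j=Cr^{1/2}$ for the coarse pieces and $\lambda_j=Cr^2$ for the fine ones. Then $\sum\lambda_j^{k/2}\lesssim r^{\frac14-\frac4N}$. By H\"older's inequality, (c) holds with $O(r^{\frac{p-2}8-\frac{12}N})$ in place of $\frac12$. It remains to take $r$ small.
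\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{rank}]
For $P\in\Kc$, divide the closure of $[-2,2]^2\setminus\bigcup R_j$ into finitely many convex polygons, which we call \emph{good}. Choose a bounded neighborhood of $P$ in $C^N([-3,3]^2)$ whose elements $\phi$ satisfy $|\phi-P|\le\lambda_j/2$ and $\mu_\phi(R_j)\le\lambda_j$ for all $j$. We also require that they satisfy the lower bound of Proposition \ref{rank} uniformly on the good polygons. Finitely many of these neighborhoods cover $\Kc$. Let $\lambda_*$ be the least $\lambda_j$ that occurs for them.

We may assume that $g$ has compact support. Let $\varepsilon$ be small. Call $(\omega,\mu)$ \emph{admissible} if $\omega\subset\Omega$ is a convex polygon,
$$\mu_g(\omega)\le\mu\le1\qquad\text{and}\qquad(\diam\omega)^N\le\varepsilon\mu.$$
Given such a pair, choose an affine map $T$ with $B(0,1)\subset K:=T^{-1}\omega\subset B(0,2)$. Let $\phi$ be $\mu^{-1}g\circ T$ minus its affine part at $0$. The derivatives of $\phi$ of order $N$ are $O(\varepsilon)$, so $\phi$ is within $O(\varepsilon)$ of its Taylor polynomial. If $k=1$, the Hessian determinant of this polynomial is $O(\varepsilon)$ on the unit disc. By compactness we can fix $\varepsilon$ so that $\phi$ always lies in one of the chosen neighborhoods.

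We claim that if $(\omega,\mu)$ is admissible and $\delta\le\mu$, then $\omega$ has a partition into at most $C_*(\mu/\delta)^{k/2}$ convex polygons $\omega'$ with
$$\mu_g(\omega')\le\delta,\qquad\Dec_p(\Nc_\delta(g,\omega'))\le C_*(\mu/\delta)^d\Lc(\delta).$$
This implies the theorem, since $\Omega$ splits into $O(1)$ polygons that are admissible with $\mu=1$.

If $\mu/\delta\le2/\lambda_*$, cut $K$ along a grid into $O(1)$ pieces. Otherwise we use induction on $\lfloor\log_2(\mu/\delta)\rfloor$. The pairs $(T(K\cap R_j),\lambda_j\mu)$ are admissible by (b), so the claim holds for them. To the intersections of $K$ with the good polygons we apply Proposition \ref{rank} at scale $\delta/\mu$. By (b), the total number of pieces is at most $(C+\frac12C_*)(\mu/\delta)^{k/2}$. Since $\Nc_{\delta/\mu}(\phi,R_j)\subset\Nc_{\lambda_j}(P,R_j)$, (c) and the triangle inequality bound the decoupling constant by
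$$\big(C+(C_*/2)^{1/p}\big)^p(\mu/\delta)^d\Lc(\delta).$$
Here $C$ does not depend on $C_*$, so the induction closes for large $C_*$.
\end{proof}

\section{The developable case}

We prove Case 1 of Proposition \ref{rank}. Let $\varepsilon$ be a small absolute constant. After cutting $K$ into $O(1)$ pieces and rescaling, we may assume that $K\subset B(0,1)$ and $|\partial^\alpha(\phi-y^2/2)|\le\varepsilon$ on $K$ for $2\le|\alpha|\le5$.

Let $m=-\phi_{xy}/\phi_{yy}$. The equation $\det D^2\phi=0$ and its derivative in $y$ show that $\partial_x+m\partial_y$ annihilates $\nabla\phi$ and $m$. Hence the interior of $K$ is foliated by chords along which the tangent plane is constant. The function $t=\phi_y$ is strictly monotone on every segment not contained in one of these chords, so it parametrizes them by an interval $I_0$.

Write the tangent plane along the chord $t$ as $\{\xi:\Xi_\xi(t)=0\}$, where
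$$\Xi_\xi(t)=a(t)\xi_1+t\xi_2-\xi_3-h(t),\qquad a=\phi_x,\quad h=x\phi_x+y\phi_y-\phi.$$
Since $\frac d{dt}=\phi_{yy}^{-1}\partial_y$, we have $a^{(j)}=O(\varepsilon)$ for $1\le j\le4$, $h'=a'x+y$ and $h''=1+O(\varepsilon)$. Thus $\Xi_\xi''=-1+O(\varepsilon)$ when $|\xi_1|\le2$. If $\xi$ lies on the surface above the chord $t$, then $\Xi_\xi(t)=\Xi'_\xi(t)=0$.

Bisect $I_0$ repeatedly into intervals $\theta$ of length $\sim c\delta^{1/2}$, with centers $t_\theta$. (If $I_0$ is shorter than this, one piece suffices.) Let $\omega_\theta$ be the convex polygon $\{t\in\theta\}$. We have $D^2\phi(v,v)=\phi_{yy}(v_2+a'v_1)^2$, so $\mu_\phi(\omega_\theta)\le\delta$ for small $c$. Also, $\Nc_\delta(\phi,\omega_\theta)$ lies in the parallelepiped
$$B_\theta=\{\xi:\;|\xi_1|\le1,\;|\Xi_\xi'(t_\theta)|\le C|\theta|,\;|\Xi_\xi(t_\theta)|\le C|\theta|^2\}.$$
For $\xi\in2B_\theta$ we have
\begin{equation}\label{Xi}
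\begin{split}
\Xi'_\xi(t)&=-(1+O(\varepsilon))(t-t_\theta)+O(|\theta|),\\
\Xi_\xi(t)&=-\tfrac12(1+O(\varepsilon))(t-t_\theta)^2+O(|\theta||t-t_\theta|+|\theta|^2).
\end{split}
\end{equation}
In particular the sets $2B_\theta$ have bounded overlap. For a dyadic subinterval $I$ of $I_0$, write $f_I=\sum_{\theta\subset I}f_\theta$ and $n_I=|I|/|\theta|$. Let $D$ be the least constant such that
$$\|f_I\|_4^4\le Dn_I\sum_{\theta\subset I}\|f_\theta\|_4^4$$
for all such $I$, whenever $\widehat{f_\theta}$ is supported in $2B_\theta$. By interpolation it suffices to show that $D\lesssim1$.

Let $s$ be a small dyadic constant and take $\varepsilon\le s^2$. Intervals with $n_I\le s^{-2}$ contribute $O_s(1)$. Divide any other $I$, with center $t_I$, into intervals $J$ of length $s|I|$. By \eqref{Xi}, the affine map $\xi\mapsto(\Xi_\xi'(t_I)/|I|,\Xi_\xi(t_I)/|I|^2)$ sends the Fourier supports of the $f_J$ into the $O(s^2)$-neighborhoods of boundedly overlapping arcs of length $O(s)$ on a parabola. Their pairwise sums therefore have bounded overlap, as in the classical argument of C\'ordoba and Fefferman. This gives
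$$\|f_I\|_4^4\lesssim\Big\|\sum_J|f_J|^2\Big\|_2^2.$$

A Whitney decomposition of each $J\times J$ yields
$$\sum_J|f_J|^2=\sum_{\sigma\le s}G_\sigma+O\Big(\sum_{\theta\subset I}|f_\theta|^2\Big),\qquad G_\sigma=\sum f_{J_1}\overline{f_{J_2}}.$$
Here $\sigma$ is dyadic, $|J_1|=|J_2|=\sigma|I|$, and $C_1\sigma|I|\le\operatorname{dist}(J_1,J_2)\lesssim\sigma|I|$ with $C_1$ a large absolute constant. Suppose that $\zeta$ lies in the Fourier support of $f_{J_1}\overline{f_{J_2}}$. By \eqref{Xi}, the function $Z(t)=a(t)\zeta_1+t\zeta_2-\zeta_3$ satisfies
$$|Z|\lesssim(\sigma|I|)^2,\qquad|Z'|\ge\sigma|I|$$
at the center of $J_1$. On an interval of length $\sigma^{1/2}|I|$, these bounds persist up to constants when $Z$ is replaced by its cubic Taylor polynomial. For a cubic they can hold only on $O(1)$ intervals of length $O(\sigma|I|)$. So each $\zeta$ lies in $O(\sigma^{-1/2})$ of the supports, and
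$$\|G_\sigma\|_2^2\lesssim\sigma^{-1/2}\sum_{J_1}\|f_{J_1}\|_4^4\le\sigma^{1/2}Dn_I\sum_{\theta\subset I}\|f_\theta\|_4^4.$$
We conclude that $D\le C_s+Cs^{1/2}D$, and we choose $s$ small.

\section{The case of nonzero curvature}

Fix a small absolute $\varepsilon_0$. Let $\Mc$ be the class of smooth $\phi$ on $[-10,10]^2$ with $\phi(0)=0$, $\nabla\phi(0)=0$ and
$$|\partial^\alpha(\phi-\phi_0)|\le\varepsilon_0,\qquad2\le|\alpha|\le N_0,$$
where $\phi_0$ is either $(x^2+y^2)/2$ or $xy$. Let $\Theta_s$ be the set of dyadic squares of side $s$ in $[0,1]^2$. For $\tau\in\Theta_s$ with center $c_\tau$, put
$$B_\tau=\{\xi:\;|\xi'-c_\tau|_\infty\le s,\;|\xi_3-\phi(c_\tau)-\nabla\phi(c_\tau)\cdot(\xi'-c_\tau)|\le s^2\}.$$

Let $A\ge1$ be arbitrary. From now on constants may depend on $A$ and $p$. For dyadic $M\ge1$, \emph{data at scale $M$} are functions $f_\theta$, $\theta\in\Theta_{1/M}$, with $\widehat{f_\theta}$ supported in $AB_\theta$. Let $D_p(M)$ be the least constant such that
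$$\Big\|\sum f_\theta\Big\|_p^p\le D_p(M)\,M'^{\,p-2}\sum\|f_\theta\|_p^p$$
for all $\phi\in\Mc$ and all data at scales $M'\le M$. It is finite.

\begin{te}\label{nondeg}
We have $D_p(M)\lesssim1$ for $2\le p<4$, and $D_4(M)\lesssim\log(2M)$.
\end{te}

This implies Case 2 of Proposition \ref{rank}. Indeed, after cutting $K$ into $O(1)$ pieces and applying affine maps we have $\phi\in\Mc$ and $K\subset[0,1]^2$. We then use the polygons $K\cap\theta$, with $M\sim C\delta^{-1/2}$. For positive curvature and $p<4$, and for the elliptic paraboloid itself, Theorem \ref{nondeg} also follows from \cite{WY} and \cite{LX}.

By interpolation we may assume that $\frac72\le p\le4$. The class $\Mc$ is invariant under parabolic rescaling. So for data at scale $M$ and $\tau\in\Theta_s$, $s\ge1/M$,
\begin{equation}\label{resc}
\Big\|\sum_{\theta\subset\tau}f_\theta\Big\|_p^p\le D_p(M)(sM)^{p-2}\sum_{\theta\subset\tau}\|f_\theta\|_p^p.
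\end{equation}

Three functions $\psi_i$ on sets $U_i$ are \emph{$\nu$-transverse} if the vectors $(-\nabla\psi_i(z_i),1)$ have determinant at least $\nu$ in absolute value, for all $z_i\in U_i$. The following is \cite[Theorem 1.7]{T}.

\begin{te}\label{tao}
There is an absolute integer $N_1\ge3$ with the following property. Let $\Gamma\ge2$. Let $\psi_1,\psi_2,\psi_3$ be smooth and $\Gamma^{-1}$-transverse on open sets $U_i\subset B(0,\Gamma)$, with all derivatives of orders $1,\dots,N_1$ bounded by $\Gamma$. Let $h_i$ be supported at distance at least $1/\Gamma$ from the complement of $U_i$. Then for $q>3$
$$\Big\|\prod_{i=1}^3\int h_i(z)e^{2\pi\sqrt{-1}\,x\cdot(z,\psi_i(z))}dz\Big\|_{L^{q/3}(\R^3)}\lesssim_q\Gamma^{O(1)}\prod_{i=1}^3\|h_i\|_2.$$
\end{te}

Fix an even Schwartz function $\chi$ with $|\chi|\ge1$ on $B(0,2)$ and $\widehat\chi$ supported in $B(0,1)$. Put
$$\eta_s(x)=s^3|\chi(sx)|^2,\qquad\varpi_s(x)=s^3(1+s|x|)^{-10}.$$
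Let $s\le1/\Gamma$, and let $\widehat{f_i}$ be supported within $O(s)$ of the graph of $\psi_i$, above points at distance at least $2/\Gamma$ from the complement of $U_i$. Slice the Fourier support of $\chi(s(\cdot-x_0))f_i$ into translates of the graph. Theorem \ref{tao}, with the Minkowski and Cauchy--Schwarz inequalities, gives for $3<q\le4$
\begin{equation}\label{loc}
\int_{B(x_0,2/s)}|f_1f_2f_3|^{q/3}\lesssim\Gamma^{O(1)}s^{-q}\Big(\sum_i|f_i|^2*\eta_s(x_0)\Big)^{q/2}.
\end{equation}
Integrating in $x_0$, we get
\begin{equation}\label{glob}
\int|f_1f_2f_3|^{q/3}\lesssim\Gamma^{O(1)}s^{3-q}\sum_i\big\||f_i|^2*\eta_s\big\|_{q/2}^{q/2}.
\end{equation}

Call three sets of data $(f^i_\theta)$ $\nu$-transverse if the restrictions of $\phi$ to the three sets $\{c_\theta:f^i_\theta\ne0\}$ are. Let $T_p(M,\nu)$ be the least constant such that
$$\int\prod_{i=1}^3\Big|\sum_\theta f^i_\theta\Big|^{p/3}\le T_p(M,\nu)\,M'^{\,p-2}\sum_{i,\theta}\|f^i_\theta\|_p^p$$
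for all $\phi\in\Mc$ and all $\nu$-transverse data at scales $M'\le M$. The rest of this section proves the following.

\begin{pr}\label{lintri}
For $\frac72\le p\le4$ there is $\nu>0$, independent of $M$, such that $D_p(M)\lesssim1+T_p(M,\nu)$.
\end{pr}

The obstacle is that a negatively curved surface may contain lines, and a line alone produces the constant $M^{p-2}$. The usual iteration of the Bourgain--Guth argument \cite{BG} therefore loses a constant at each step. We first give a version of that argument which sets the asymptotic directions aside, and gains on everything else.

Let $\Lambda$ be large and dyadic, and let $\kappa=\Lambda^{-100}$. Suppose that we are given $O(\Lambda^2)$ indices $i$, and for each of them:
\begin{itemize}
\item a rectangle $U_i$ of diameter $O(1)$, and a set $K_i\subset U_i$ at distance $\gtrsim1/\Lambda$ from $\partial U_i$;
\item a function $\psi_i$ on $U_i$ with $|D^3\psi_i|\lesssim\Lambda$, whose gradient is uniformly bounded and bi-Lipschitz;
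\item a function $g_i=\sum_\rho g_{i,\rho}$, where $\rho$ runs over the squares of a $\kappa$-grid and $\widehat{g_{i,\rho}}$ is supported in $\Nc_{\kappa^2}(\psi_i,K_i\cap3\rho)$.
\end{itemize}
Given a unit vector $e$ and $c\in\R$, call $i$ \emph{null} if $|\partial_e\psi_i-c|+|\partial_e^2\psi_i|\le2/\Lambda$ somewhere on $K_i$.

\begin{lem}\label{BG}
Let $\mathfrak E$ be a family of sets of indices such that, for each $(e,c)$, some member contains all null indices. Then
$$\Big\|\min_{\Ec\in\mathfrak E}\Big|\sum_{i\notin\Ec}g_i\Big|\Big\|_p^p\lesssim\kappa^{\frac12}\kappa^{2-p}\sum_{i,\rho}\|g_{i,\rho}\|_p^p+\kappa^{-O(1)}\sup\int\prod_{l=1}^3|g_{i_l,\rho_l}(x+y_l)|^{\frac p3}dx.$$
The supremum is over all $y_l\in\R^3$ and all triples for which the $\psi_{i_l}$ are $\kappa^2$-transverse on the squares $10\rho_l$.
\end{lem}
\begin{proof}
There are at most $\kappa^{-3}$ nonzero pieces. For each choose $z_{i,\rho}\in K_i\cap3\rho$. Tile $\R^3$ by cubes $\Delta$ of side $\kappa^{-2}$. For fixed $\Delta$ let $a_{i,\rho}=\sup_\Delta|g_{i,\rho}|$, and call a piece \emph{significant} if $a_{i,\rho}\ge\kappa^{10}\max a$. The other pieces add up to at most $\kappa^7\max a$. This is acceptable, since $\sum_\Delta|\Delta|\sup_\Delta|g_{i,\rho}|^p\lesssim\kappa^{-6}\|g_{i,\rho}\|_p^p$.

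Among the points $\nabla\psi_i(z_{i,\rho})$ of the significant pieces, take two at maximal distance. If a third lies at distance at least $C\kappa$ from the line through them, the three pieces are $\kappa^2$-transverse. The sum of all $a_{i,\rho}$ is then at most $\kappa^{-13}$ times the geometric mean of these three. For $x\in\Delta$ we have
$$a_{i,\rho}^{p/3}\lesssim\kappa^{-6}\int|g_{i,\rho}(x+y)|^{p/3}\varpi_{\kappa^2}(y)dy,$$
so such cubes are controlled by the last term.

For each remaining cube there is $(e,c)$ with $|\partial_e\psi_i(z_{i,\rho})-c|\lesssim\kappa$ for all significant pieces. Choose $\Ec$ containing the null indices. The significant pieces with $i\notin\Ec$ satisfy $|\partial_e^2\psi_i(z_{i,\rho})|\ge1/\Lambda$. Sort them into $O(\Lambda^6)$ groups, according to $i$ and to the square of side $c_1\Lambda^{-2}$ containing $z_{i,\rho}$, where $c_1$ is a small constant. Each group has $O(1/\kappa)$ pieces. After multiplication by $\chi(\kappa^2(\cdot-x_\Delta))$, with $x_\Delta$ the center of $\Delta$, their Fourier supports lie in tangent boxes of dimensions $O(\kappa)\times O(\kappa)\times O(\kappa^2)$.

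We count the overlap of the pairwise sums of the doubled boxes in one group. There $D^2\psi_i=H+O(c_1/\Lambda)$, for a fixed form $H$ with $|\det H|\sim1$ and $|H(e,e)|\ge1/\Lambda$. Let $e^*$ be a unit vector with $H(e,e^*)=0$. Then $|H(e^*,e^*)|\sim|H(e,e)|$. If two sums meet, there are points $z$, $z+u+v$ below the first pair of boxes and $z+u$, $z+v$ below the second, with
$$|H(u,v)|\lesssim\kappa^2+\frac{c_1}\Lambda|u||v|,\qquad|H(e,u)|\lesssim\kappa+\frac{c_1}\Lambda|u|,$$
and likewise for $H(e,v)$. Suppose that $|u|,|v|\ge\kappa\Lambda/c_1$. Then both directions are $\pm e^*+O(c_1/\Lambda)$, and we get $|u||v|/\Lambda\lesssim\kappa^2$, which is false. Hence $\min(|u|,|v|)\lesssim\kappa\Lambda$, and the overlap is $O(\Lambda^2)$.

By Lemma \ref{box} and H\"older's inequality, these pieces decouple with constant
$$O\big(\Lambda^{6(p-1)}(\Lambda^2/\kappa)^{\frac p2-1}\big)\lesssim\kappa^{\frac12}\kappa^{2-p}.$$
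Summing over $\Delta$ finishes the proof.
\end{proof}

Now let $\phi_0=xy$. At each point $D^2\phi$ has a null direction $(1,a)$ with $a=O(\varepsilon_0)$. The tangent vector above it is $(1,\ab)$, where
$$\ab=(a,\phi_x+a\phi_y)$$
is a Lipschitz map into $\R^2$. We group the squares $\theta$ according to the value of $\ab$. A \emph{$w$-window} $W$ is a union, possibly empty, of dyadic squares of side $w$ with a common vertex. We write $\theta\prec W$ if $\ab(c_\theta)\in W$, and $f_W=\sum_{\theta\prec W}f_\theta$.

\begin{lem}\label{window}
There are constants $c,C,w_0>0$ such that, for data at scale $M$ and each $w$-window $W$ with $C/M\le w\le w_0$,
$$\Big\|\min_{W'}|f_W-f_{W'}|\Big\|_p^p\lesssim w^cD_p(M)M^{p-2}\sum_{\theta\prec W}\|f_\theta\|_p^p.$$
Here $W'$ runs over the $\frac w2$-windows contained in $W$.
\end{lem}
\begin{proof}
Let $(a_0,c_0)=\ab(c_{\theta_0})$ for some $\theta_0\prec W$. Replacing $\phi$ by $\phi(x,y+a_0x)-c_0x$ is a linear change of variables in $\R^3$, and it subtracts $(a_0,c_0)$ from $\ab$. On the projection $K$ of $\bigcup_{\theta\prec W}AB_\theta$ we then have $|\ab|\lesssim w$, and so $|\phi_x|+|\phi_{xx}|\lesssim w$. Since $\phi_{xy}\sim1$, we can write
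$$\phi_x(x,y)=(y-Y(x))\,b(x,y),\qquad b\sim1,$$
with $Y'$ and $b$ bounded in $C^{N_0-2}$. Thus
\begin{equation}\label{curve}
|y-Y(x)|+|Y'(x)|\lesssim w\quad\text{on }K.
\end{equation}

Take a dyadic $\Lambda\sim w^{-\beta}$, where $\beta$ is a small absolute constant chosen below. We set $N_0=N_1+3+\lceil2/\beta\rceil$. Cut the $x$-axis into intervals of length $\Lambda^{-1/2}$. On each of them, $Y'$ and its first $N_1$ derivatives are within $O(w)$ of those of a Taylor polynomial $P$ of degree $N_0-3$. Mark the endpoints of these intervals, and of the components of the sets $\{|P|\le C'w\}$ in them, with $C'$ large. There are $O(\Lambda^{1/2})$ marked points.

Consider the dyadic intervals $J$ of length $1/\Lambda$ that contain the abscissa of some $c_\theta$, $\theta\prec W$. Call $J$ \emph{regular} if $5J$ contains no marked point. By \eqref{curve}, the $\theta$ above irregular intervals lie in $O(\Lambda^{-1/2}/w)$ squares of $\Theta_w$. By flat decoupling and \eqref{resc}, their contribution to each of the $O(1)$ functions $f_W-f_{W'}$ is acceptable. We discard them.

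If $J$ is regular, \eqref{curve} shows that $|P|\le C'w$ on $5J$. Markov's inequality then gives $|Y^{(j+1)}|\lesssim\Lambda^jw$ on $5J$ for $0\le j\le N_1$. Dilate $\xi_2$ and $\xi_3$ by $1/w$, so that $\phi$ becomes $\psi(x,y)=\phi(x,wy)/w$. The part of $K$ above $3J$ now lies well inside a rectangle $U_J$ with base $5J$ and height $O(1)$. On $U_J$, the Leibniz rule gives
$$|\nabla\psi|+|\psi_{xx}|\lesssim1,\quad\psi_{xy}=1+O(\varepsilon_0),\quad|\psi_{yy}|\lesssim w,\quad|D^j\psi|\lesssim\Lambda^{j-2}$$
for $3\le j\le N_1$. In particular $\nabla\psi$ is bi-Lipschitz on $U_J$. The Fourier supports lie within $O(M^{-2}/w)=O(w)$ of the graph of $\psi$, and $w\ll\kappa^2$ if $\beta$ is small.

We apply Lemma \ref{BG}. The indices are the pairs $i=(J,Q)$, with $J$ regular and $Q\subset W$ a dyadic square of side $w/2$. Let $g_i$ be the sum of the $f_\theta$ with $c_\theta$ above $J$ and $\theta\prec Q$. Let $K_i$ be the projection of their boxes, and let $U_i=U_J$. The pieces $g_{i,\rho}$ are defined by a smooth partition of unity in the new variable $\xi'$.

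Let us locate the null indices for a pair $(e,c)$. If $|e_1|$ is less than a small constant, then $|\partial_e^2\psi|\le2/\Lambda$ forces $|e_1|\lesssim1/\Lambda$. So $|e_2\phi_y-c|\lesssim1/\Lambda$ at the point in question. As $\frac d{dx}\phi_y(x,Y(x))\sim1$, there are only $O(1)$ null indices. For the other $e$, put $t=we_2/e_1$. Nullity implies that
$$|\phi_{xx}+2t\phi_{xy}+t^2\phi_{yy}|+|\phi_x+t\phi_y-wc/e_1|\lesssim w/\Lambda,$$
and therefore $\ab=(t,wc/e_1)+O(w/\Lambda)$, at the point in question. All the relevant $Q$ then meet one disc of radius $O(w/\Lambda+1/M)\le w/8$, so they form a $\frac w2$-window. We may thus let $\mathfrak E$ consist of the sets $\{i:Q\subset W'\}$ and of all sets of $O(1)$ indices. Since $W'$ may be empty,
\begin{equation}\label{pt}
\min_{W'}|f_W-f_{W'}|\le\min_{\Ec\in\mathfrak E}\Big|\sum_{i\notin\Ec}g_i\Big|+O(\max_i|g_i|).
\end{equation}

Write $g_i=\sum_{\tau\in\Theta_w}g_{i,\tau}$ by grouping the $\theta$, and put $\Sigma=w^{2-p}\sum_{i,\tau}\|g_{i,\tau}\|_p^p$. By \eqref{resc} it suffices to bound the $p$-th power of the $L^p$ norm of \eqref{pt} by $O(w^c\Sigma)$. For fixed $i$, the Fourier supports of the $g_{i,\tau}$ project to boundedly overlapping intervals of length $O(w)$ on the $x$-axis. Flat decoupling gives $\sum_i\|g_i\|_p^p\lesssim\Lambda^{2-p}\Sigma$, and also
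$$\kappa^{2-p}\sum_{i,\rho}\|g_{i,\rho}\|_p^p\lesssim w^{2-p}\sum_{i,\tau,\rho}\|g_{i,\tau,\rho}\|_p^p\lesssim\Sigma.$$
The last step is interpolation between $p=2$ and $p=\infty$ for the partition of unity.

It remains to treat the trilinear term. Each factor is a sum of $O(1/w)$ functions $g_{i,\tau,\rho}$. Their Fourier supports lie in boxes of dimensions $O(w)\times O(\kappa)\times O(w)$, whose doubles lie above $10\rho$ and within $O(w)$ of the graph. Use \eqref{glob} with $q=\frac72$, $s=w$ and $\Gamma=\kappa^{-O(1)}$, after translating each rectangle to the origin. Local $L^2$ orthogonality and H\"older's inequality give the $l^q$ trilinear decoupling constant
$$\kappa^{-O(1)}w^{3-q}w^{1-\frac q2}=\kappa^{-O(1)}w^{\frac14}w^{2-q}.$$
Multilinear interpolation with the triangle inequality in $L^\infty$ now bounds the last term in Lemma \ref{BG} by $\kappa^{-O(1)}w^{1/4}\Sigma$. The exponent $O(1)$ is absolute, and we choose $\beta$ so that $\kappa^{-O(1)}\le w^{-1/8}$.
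\end{proof}

\begin{proof}[Proof of Proposition \ref{lintri}]
Let $\Lambda$ be a large constant, $\kappa=\Lambda^{-100}$ and $\nu=\kappa^2$. Take data at scale $M\ge C/\kappa$, smaller scales being trivial. Normalize so that $M^{p-2}\sum\|f_\theta\|_p^p=1$. We use Lemma \ref{BG} with $\psi_i=\phi$, forming $g_{i,\rho}$ by grouping the $\theta\subset\rho$. By \eqref{resc}, its right side is
$$O\big(\kappa^{1/2}D_p(M)+\kappa^{-O(1)}T_p(M,\nu)\big).$$
In the elliptic case we take a single index, which is never null, and we are done.

In the hyperbolic case, let $\ab'$ be the analogue of $\ab$ with $x$ and $y$ exchanged. Take a dyadic $w_1\sim C/\Lambda$. The index of $\theta$ is the pair of dyadic $w_1$-squares containing $\ab(c_\theta)$ and $\ab'(c_\theta)$. Only $O(\Lambda^2)$ indices occur, as both maps are Lipschitz. If $i$ is null for $(e,c)$, then $(e,c)\in\R^3$ is within angle $O(1/\Lambda)$ of an asymptotic direction at a point of $K_i$, and $e$ determines which of the two. So the null indices belong to one $w_1$-window for $\ab$ or for $\ab'$. Lemma \ref{BG} therefore controls $\min_W|\sum f_\theta-f_W|$, over the $w_1$-windows of both kinds.

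Let $f^*_w$ be the maximum of $|f_W|$ over all $w$-windows. Each $\theta$ belongs to $O(1)$ of them, so Lemma \ref{window} gives
$$\|f^*_w\|_p\le\|f^*_{w/2}\|_p+O\big((w^cD_p(M))^{1/p}\big).$$
When $w\sim1/M$, a window contains $O(M)$ squares $\theta$ by \eqref{curve}. Then $\|f^*_w\|_p\lesssim1$ by flat decoupling. Summing the geometric series, we obtain
$$D_p(M)\le C(\kappa^{1/2}+w_1^c)D_p(M)+C_\Lambda(1+T_p(M,\nu)).$$
It remains to take $\Lambda$ large.
\end{proof}

\section{Below the critical exponent}

We write $\E_\theta$ and $\E_\tau$ for averages over $\Theta_{1/M}$ and $\Theta_s$. Given data at scale $M$, put
$$F_\tau=\frac1{sM}\sum_{\theta\subset\tau}f_\theta,\qquad F=F_{[0,1]^2},\qquad h=\E_\theta|f_\theta|^2,\qquad E_p=\E_\theta\|f_\theta\|_p^p.$$
Then $F=s\sum_{\tau}F_\tau$, and \eqref{resc} gives $\E_\tau\|F_\tau\|_p^p\le D_p(M)E_p$. Since $\nabla\phi$ is bi-Lipschitz, for $\xi'\ne0$ and $t\ge s$ we have
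\begin{equation}\label{frac}
\E_\tau1_{\{|\xi_3-\nabla\phi(c_\tau)\cdot\xi'|\le t|\xi'|\}}\lesssim t.
\end{equation}

Let $P_\sigma$, for dyadic $\sigma\ge\sigma_0=CM^{-2}$, be Littlewood--Paley projections on $\R^3$, with $P_{\sigma_0}$ collecting all lower frequencies. The Fourier transform of $|F|^2$ is supported where $|\xi|\lesssim1$ and $|\xi_3|\lesssim|\xi'|+M^{-2}$. So if $C$ is large, then $|\xi'|\sim\sigma$ on the Fourier support of $P_\sigma|F|^2$ for $\sigma>\sigma_0$. The next lemma is in the spirit of the high-low method of \cite{GMW}.

\begin{lem}\label{HL}
For $2\le p\le4$,
$$\big\|P_\sigma|F|^2\big\|_{p/2}^{p/2}\lesssim\begin{cases}\sigma^{\frac p2-1}D_p(M)E_p,&\sigma>1/M,\\(\sigma M^2)^{1-\frac p2}E_p,&\sigma\le1/M.\end{cases}$$
The second bound also holds for $P_\sigma h$, for every $\sigma$.
\end{lem}
\begin{proof}
Let $s=\min(1,\max(\sigma,1/M))$. In $|F|^2=s^2\sum F_\tau\overline{F_{\tau'}}$, only pairs at distance $O(s)$ survive $P_\sigma$. The Fourier support of such a product lies in the box
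$$|\xi'|\lesssim s,\qquad|\xi_3-\nabla\phi(c_\tau)\cdot\xi'|\lesssim s^2.$$
By \eqref{frac}, a frequency of $P_\sigma$ lies in a proportion $O(s^2/\sigma)$ of the doubled boxes. With kernels $k_\tau$ as in Lemma \ref{box}, we get
$$\|P_\sigma\E_\tau(G_\tau*k_\tau)\|_r^r\lesssim(s^2/\sigma)^{r-1}\E_\tau\|G_\tau\|_r^r$$
for arbitrary $G_\tau$ and $r=2$. The case $r=1$ is trivial, so this holds for $r=p/2$. Apply it to $G_\tau=F_\tau\overline{F_{\tau'}}$, noting that $F_\tau=f_\theta$ when $s=1/M$. The proof for $h$ is the same, and $P_\sigma h=0$ for $\sigma\gg1/M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nondeg} for $p<4$]
Take $\nu$ from Proposition \ref{lintri}, and let $s\ll\nu$ be a small constant. Scales $M\le C/s$ are trivial. For larger $M$, summing Lemma \ref{HL} over $\sigma\lesssim s$ gives
$$\big\||F|^2*\eta_s\big\|_{p/2}^{p/2}\lesssim(1+s^{\frac p2-1}D_p(M))E_p.$$
Inserting this into \eqref{glob} with $q=p$, we find
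$$T_p(M,\nu)\le C_{\nu,s}+C_\nu s^{2-\frac p2}D_p(M).$$
Since $p<4$, the last term can be absorbed in Proposition \ref{lintri} when $s$ is small.
\end{proof}

\section{The critical exponent}

In this section $p=4-\frac1{100}$. We know that $D_p(M)\lesssim1$, for every value of $A$. Let $\nu$ be given by Proposition \ref{lintri} for the exponent $4$. We regard three $\nu$-transverse sets of data as one set of data with values in $\mathbb C^3$, and keep the notation of the last section. We may assume that $M$ is large. Our goal is
\begin{equation}\label{goal}
\big\|\min_i|F^i|\big\|_4^4\lesssim E_4\log M.
\end{equation}
Since $|F^1F^2F^3|^{1/3}\le\varepsilon\max|F^i|+\varepsilon^{-2}\min|F^i|$, this gives
$$T_4(M,\nu)\lesssim\varepsilon^4D_4(M)+\varepsilon^{-8}\log M.$$
For small $\varepsilon$, Proposition \ref{lintri} then completes the proof of Theorem \ref{nondeg}.

Put $V=M^6$ and $U_\alpha=\{\min_i|F^i|>\alpha\}$. The parameters $\alpha$ and $b$ below are dyadic.

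\begin{pr}\label{level}
If $E_4+E_p\lesssim V$ and $\alpha\ge1$, then
$$\alpha^4|U_\alpha|\lesssim\frac V{\alpha^2}+\sum_{b\ge\max(1,\alpha/M)}(b^{4-p}E_p)^{\frac{15}{16}}\Big(Vb^{-\frac12}+V\frac{\alpha\log^3M}{Mb}\Big)^{\frac1{16}}.$$
\end{pr}

\begin{proof}[Proof of \eqref{goal}, assuming Proposition \ref{level}]
Tile $\R^3$ by cubes $B$ of side $M^2$, with centers $x_B$, and let $\chi_B=\chi((\cdot-x_B)/M^2)$. It suffices to bound the integral over $B$ by $O(\log M)\,\E_\theta\|\chi_Bf_\theta\|_4^4$. Normalize the last average to equal $V=|B|$, and replace $f_\theta$ by $\chi_B^2f_\theta$. This only increases $A$. By H\"older's inequality, $E_4+E_p\lesssim V$. We must show that
$$\sum_{\alpha\ge1}\alpha^4|U_\alpha|\lesssim V\log M.$$

For $\alpha\le M$ the proposition gives $\alpha^4|U_\alpha|\lesssim V+V(\alpha M^{-1}\log^3M)^{1/16}$. These terms add up to $O(V\log M)$.

For $\alpha>M$ we pass to the data $(f_\theta1_{|f_\theta|>c\alpha/M})*k_\theta$, where $k_\theta$ is the kernel of Lemma \ref{box} for $AB_\theta$. If $c$ is small, this changes $F$ by at most $\alpha/2$. Put
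$$e_\alpha=(\alpha/M)^{4-p}\,\E_\theta\int_{|f_\theta|>c\alpha/M}|f_\theta|^p,\qquad\text{so that}\qquad\sum_\alpha e_\alpha\lesssim V.$$
Apply the proposition to the new data at level $\alpha/2$, and write $b=L\alpha/(2M)$. As $b\ge L\ge1$, the sum over $L$ converges, and
$$\alpha^4|U_\alpha|\lesssim\alpha^{-2}V+e_\alpha^{15/16}(V\log^3M)^{1/16}.$$
By Bernstein's inequality, $U_\alpha$ is empty for $\alpha>M^{O(1)}$. So H\"older's inequality bounds the sum over $\alpha>M$ by $O(V\log^{1/4}M)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{level}]
Since $\|F\|_p^p\lesssim V$, we may assume that $\alpha$ is large. The plan is to repeat the argument of the last section at a scale $s$ that depends on $\alpha$, with a truncated square function.

\medskip
\textbf{Step 1. The size of $h$.} Let $h^*$ be the Hardy--Littlewood maximal function of $h$. For $b\ge2$, let $Z_b$ be the union of the dyadic cubes of side $M$ on which $b^2/4<\sup h^*\le b^2$. Let $Z_1$ be the union of the remaining cubes. Since $|F|\le Mh^{1/2}$, the set $U_\alpha$ meets $Z_b$ only if $b\ge\alpha/M$.

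Write $h=\sum h_R$, over dyadic $M\le R\le1/\sigma_0$. Here $h_R=P_{1/R}h$ for $R>M$, and $h_M$ collects the remaining $O(1)$ projections. Lemma \ref{HL} with exponent $4$, and Bernstein's inequality, give
$$\|h_R\|_2^2\lesssim RM^{-2}V,\qquad\|h_R\|_\infty\lesssim M^2/R.$$

Let $b$ be large. The terms with $R>CM^2/b^2$ contribute at most $b^2/8$ to $h^*$. For the other $R$ put
$$\varepsilon_R=(\log M)^{-1}+(Rb^2/M^2)^{1/4},$$
so that $\sum\varepsilon_R\lesssim1$. Each cube of $Z_b$ contains a point where $h_R^*\gtrsim\varepsilon_Rb^2$ for some such $R$. As $\widehat{h_R}$ is supported in $B(0,C/R)$, the function $h_R^*$ is essentially constant on cubes of side $R$. By the $L^2$ maximal theorem, $Z_b\subset\bigcup_RY_R$, where $Y_R$ is a union of dyadic $R$-cubes that meet $Z_b$, and
$$|Y_R|\lesssim\varepsilon_R^{-2}b^{-4}RM^{-2}V.$$
Consequently, for each fixed $r>0$,
\begin{equation}\label{Y}
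\sum_R|Y_R|^r\lesssim(b^{-6}V)^r,\qquad\sum_R\frac{|Y_R|}R\lesssim\frac{V\log^3M}{b^4M^2}.
\end{equation}

In particular $|Z_b|\lesssim b^{-6}V$. So the sets $Z_b$ with $b\ge c\alpha$ contribute $O(\alpha^{-2}V)$ to $\alpha^4|U_\alpha|$. We now fix $b$ with $\max(1,\alpha/M)\le b<c\alpha$, and set
$$s=C_0b/\alpha.$$
Here $C_0$ is a large dyadic constant, and $c$ is so small that $s\ll\nu$. Note that $s\ge C_0/M$. The implicit constants in Steps 2 and 3 do not depend on $C_0$, until we fix its value.

\medskip
\textbf{Step 2. Truncation.} For $\tau\in\Theta_s$ let $u_\tau=|F_\tau|^2*\varpi_s$. This function is essentially constant on cubes of side $1/s$, and $|F_\tau|^2\lesssim u_\tau$. For $H>0$ define
$$\Phi(u)=\min(u,H\sqrt u),\qquad G^H=\E_\tau\Phi(u_\tau).$$
The function $\Phi$ is concave. It plays the role of the pruning of wave packets in \cite{GMW}.

Let $\Delta\subset Z_b$ be a dyadic cube of side $1/s$ that meets $U_\alpha$, with center $x_\Delta$. Let $F'$ be the part of $F=s\sum F_\tau$ coming from those $\tau$ with $u_\tau(x_\Delta)\le H^2$. On $\Delta$ we have
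$$|F-F'|\lesssim\frac{G^H(x_\Delta)}{sH},\qquad|F'|\lesssim\frac{G^H(x_\Delta)^{1/2}}s.$$
By Plancherel's theorem, also $|F'|^2*\eta_s(x_\Delta)\lesssim G^H(x_\Delta)$.

Suppose that $G^H(x_\Delta)\le c_1\alpha sH$ for a small constant $c_1$, as is the case for large $H$. Then all three components of $F'$ exceed $\alpha/2$ in absolute value on $U_\alpha\cap\Delta$. This forces $H\gtrsim\alpha s=C_0b$. We may thus take the least dyadic $H$ with this property, and write $H=\lambda b$ with $\lambda\ge1$. From \eqref{loc} with $q=\frac72$, applied to $F'$, and from the minimality of $H$, we get
\begin{equation}\label{cube}
|U_\alpha\cap\Delta|\lesssim\lambda^{7/4},\qquad G^{H}\ge G^{H/2}\gtrsim C_0\lambda b^2\quad\text{on }\Delta.
\end{equation}

\medskip
\textbf{Step 3. Telescoping.} Fix $H=\lambda b$. Let $r_j=2^j/s$ for $0\le j\le J$, where $r_J=M$. Fix a smooth probability density supported in the unit disc, and let $\Ac_j$ be convolution in $x'=(x_1,x_2)$ with its dilate to scale $r_j$. Put
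$$u_{\tau,j}=\Ac_j\cdots\Ac_1u_\tau,\qquad G_j=\E_\tau\Phi(u_{\tau,j}),\qquad v_j=(1-\Ac_{j+1})G_j.$$
Jensen's inequality gives $\Ac_{j+1}G_j\le G_{j+1}$. Therefore
$$G^H=G_0\le\sum_{j<J}v_j+G_J.$$

On each horizontal plane the $f_\theta$ are locally orthogonal at scale $M$. Also $h\lesssim h*\varpi_{1/M}$, by the Fourier support of $h$. It follows that
\begin{equation}\label{low}
G_J\le\E_\tau u_{\tau,J}\lesssim h*\varpi_{1/M}\lesssim h^*.
\end{equation}
Thus $G_J\lesssim b^2$ on $Z_b$. We fix $C_0$ so large that $\sum v_j\ge\lambda b^2$ on each cube in \eqref{cube}. Counting these cubes by Chebyshev's inequality, and using $\alpha s\sim b$, we obtain
\begin{equation}\label{count}
\alpha^4|U_\alpha\cap Z_b|\lesssim\sum_{\lambda\ge1}\lambda^{-1/4}s^{-1}\Big(\sum_{j<J}\|v_j\|_{L^2(Z_b)}\Big)^2.
\end{equation}
Here $\lambda$ is dyadic, and the $v_j$ depend on it.

\medskip
\textbf{Step 4. Derivatives of $\Phi(u_{\tau,j})$.} Let $\nabla'$ be the gradient in $x'$, and let $X_\tau=\partial_3-\nabla\phi(c_\tau)\cdot\nabla'$. In the coordinates
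$$y'=s(x'+x_3\nabla\phi(c_\tau)),\qquad y_3=s^2x_3,$$
we have $2^j\nabla_y=(r_j\nabla',r_js^{-1}X_\tau)$. Let $m_{\tau,j}(y)$ be the supremum of $2^j|\nabla_yu_{\tau,j}|+4^j|\nabla^2_yu_{\tau,j}|$ over $B(y,2^j)$.

In these coordinates $F_\tau$ is, up to a modulation, the function $F$ of data at scale $2^J=sM$. So Lemma \ref{HL} applies to it, with $D_p\lesssim1$. Consider the piece $P_\sigma|F_\tau|^2$ in $L^{p/2}$. The derivatives cost a factor $O(2^j\sigma(1+2^j\sigma))$, and the supremum costs $O((1+2^j\sigma)^3)$. The operator $\Ac_j$ gains $(1+2^j\sigma)^{-10}$, because the horizontal frequency is $\sim\sigma$. (If $j=0$, or for the lowest piece, then $2^j\sigma\lesssim1$ and no gain is needed.) The other convolutions are uniformly bounded. Since
$$\sum_\sigma\frac{2^j\sigma}{(1+2^j\sigma)^6}\max\Big(\sigma,\frac{4^{-J}}\sigma\Big)^{1-\frac2p}\lesssim2^{-j(1-\frac2p)},$$
we conclude, back in the $x$ variables, that
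\begin{equation}\label{m}
\E_\tau\|m_{\tau,j}\|_{p/2}^{p/2}\lesssim2^{-j(\frac p2-1)}E_p.
\end{equation}

As $u=u_{\tau,j}$ is nonnegative, Taylor's formula in the direction of $-\nabla_yu$ gives Glaeser's inequality $|2^j\nabla_yu|^2\le2u\,m_{\tau,j}$. Moreover $\Phi'(u)^2\le\min(1,H^2/u)$. Hence, almost everywhere,
\begin{equation}\label{grad}
r_j^2|\nabla'\Phi(u)|^2+\frac{r_j^2}{s^2}|X_\tau\Phi(u)|^2\lesssim\min(m_{\tau,j}^2,H^2m_{\tau,j})\le H^{4-p}m_{\tau,j}^{p/2}.
\end{equation}

\medskip
\textbf{Step 5. Averaging over $\tau$.} We use a form of the velocity averaging lemma of Golse, Lions, Perthame and Sentis \cite{GLPS}. For $t\ge s$ and $w_\tau\in H^1(\R^3)$,
\begin{multline}\label{avg}
\|(1-\Ac_{j+1})\E_\tau w_\tau\|_2^2\\
\lesssim\E_\tau\Big(t\min\big(\|w_\tau\|_2^2,r_j^2\|\nabla'w_\tau\|_2^2\big)+\frac{r_j^2}t\|X_\tau w_\tau\|_2^2\Big).
\end{multline}
To prove it, fix $\xi$ and put $\varrho=\min(1,r_j|\xi'|)$ and $d_\tau=|\xi_3-\nabla\phi(c_\tau)\cdot\xi'|/|\xi'|$. The symbol of $1-\Ac_{j+1}$ is $O(\varrho)$. By \eqref{frac}, $\E_\tau(t+d_\tau^2/t)^{-1}\lesssim1$. So the Cauchy--Schwarz inequality gives
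$$\varrho^2|\E_\tau\widehat{w_\tau}|^2\lesssim\E_\tau\,\varrho^2(t+d_\tau^2/t)|\widehat{w_\tau}|^2,$$
and we integrate in $\xi$.

First take $t=s$ and $w_\tau=\Phi(u_{\tau,j})$. By \eqref{m} and \eqref{grad},
\begin{equation}\label{first}
s^{-1}\|v_j\|_2^2\lesssim2^{-j(\frac p2-1)}(\lambda b)^{4-p}E_p.
\end{equation}

For large $b$ we need a second bound, which uses the smallness of $Z_b$. Let $\zeta$ be a cutoff that equals $1$ on the $R$-neighborhood of $Y_R$, is supported in its $2R$-neighborhood, and satisfies $|\nabla\zeta|\lesssim1/R$. Since $r_{j+1}\le M\le R$, we have $v_j=(1-\Ac_{j+1})(\zeta G_j)$ on $Y_R$.

Now $\Phi(u)^2\le H^2u$, and $u_{\tau,J}$ is an average of translates of $u_{\tau,j}$ by at most $2M$. Each cube of $Y_R$ contains a point where $h^*\le b^2$. So the bound $\E_\tau u_{\tau,J}\lesssim h*\varpi_{1/M}$ in \eqref{low} gives
$$\E_\tau\int_{\operatorname{supp}\zeta}\Phi(u_{\tau,j})^2\lesssim H^2b^2|Y_R|.$$
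Apply \eqref{avg} with $w_\tau=\zeta\Phi(u_{\tau,j})$ and $t=\max(s,M/R)$, using the first entry of the minimum. When $X_\tau$ falls on $\zeta$, we use $r_j^2/(tR^2)\le t$. When it falls on $\Phi(u_{\tau,j})$, we use the bound $H^2m_{\tau,j}$ in \eqref{grad}, H\"older's inequality and \eqref{m}. The result is
$$s^{-1}\|v_j\|^2_{L^2(Y_R)}\lesssim H^2b^2|Y_R|\Big(1+\frac M{sR}\Big)+H^2|Y_R|^{1-\frac2p}V^{\frac2p}.$$
We sum over $R$ by \eqref{Y}. Since $\frac{12}p-4<-\frac12$ and $s\sim b/\alpha$,
\begin{equation}\label{second}
s^{-1}\|v_j\|^2_{L^2(Z_b)}\lesssim\lambda^2\Big(Vb^{-\frac12}+V\frac{\alpha\log^3M}{Mb}\Big).
\end{equation}
For $b\lesssim1$ this already follows from \eqref{first}.

Finally, insert into \eqref{count} the geometric mean of \eqref{first} and \eqref{second}, with weights $\frac{15}{16}$ and $\frac1{16}$. The sum over $j$ converges. So does the sum over $\lambda$, because $-\frac14+\frac1{100}+\frac18<0$. This gives the term with index $b$ in the proposition.
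\end{proof}

\section{Final remarks}\label{s7}

The logarithm in Theorem \ref{main} is necessary, by the lattice example familiar from the periodic Strichartz estimate (see \cite{HK}). Let $g(\xi')=|\xi'|^2$, and consider any partition of $\Omega$ into polygons of diameter $O(\delta^{1/2})$. This includes every partition with $\mu_g(\omega)\le\delta$. Choose an $n\times n$ portion of a square lattice, with $n\sim\delta^{-1/2}$, whose points $z$ lie in the interiors of distinct polygons. Let
$$f(x)=\chi(\varepsilon x)\sum_ze^{2\pi ix\cdot(z,|z|^2)}.$$
For small $\varepsilon$, the ratio $\|f\|_4^4/\sum\|f_\tau\|_4^4$ is $n^{-2}$ times the number of quadruples $z,z+u,z+v,z+u+v$ of these points with $u\cdot v=0$. Take $u$ and $v$ parallel to $m$ and $m^\perp$, for a primitive integer vector $m$ with $|m|\ll n$. This gives $\gtrsim n^2\sum_m(n/|m|)^2\sim n^4\log n$ quadruples. The ratio is thus $\gtrsim\delta^{-1}\log\frac1\delta$, which matches \eqref{maineq}.

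This example shows that the bound is optimal over the class of surfaces. It does not show that the logarithm is present for each surface with $k=2$, and we do not know whether it is.

The $l^p$ sum in Theorem \ref{main} cannot in general be upgraded to an $l^2$ sum. For the hyperbolic paraboloid, no partition into flat sets admits an $l^2$ decoupling in $L^4$, even with a loss $\delta^{-\epsilon}$ \cite{GMO}.

\end{document}
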